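# Mixed packing–covering LPs in time $\tilde O\big(N+\sqrt{N(m+n)}/\varepsilon\big)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve mixed packing–covering linear programs with $m$ constraints, $n$ variables and $N$ nonzeros to relative accuracy $\varepsilon$ in randomized time $\tilde O(N+\sqrt{N(m+n)}/\varepsilon)$, independently of the width. This extends to mixed programs both the $\tilde O(N/\varepsilon)$ and the $\tilde O(N+(m+n)/\varepsilon^2)$ bounds known for pure packing and covering, and it improves on them even in the pure case. We also give a deterministic algorithm with work $\tilde O(N/\varepsilon)$ and depth $\tilde O(1/\varepsilon)$. The randomized algorithm rests on a solver for signed linear inequalities implemented with dynamic parameterized subset sampling.

## 1. Introduction

Let $P$ and $C$ be nonnegative matrices with $n$ columns, $m$ rows in total and $N$ nonzeros in total. We assume every row and every variable has a nonzero. The *mixed packing–covering* problem is
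$$\text{find } x\ge0 \text{ with } Px\le \mathbf 1,\quad Cx\ge \mathbf 1. \tag{1}$$
For $\varepsilon\in(0,1)$, an *$\varepsilon$-solution* is an $x\ge 0$ with $Px\le(1+\varepsilon)\mathbf 1$ and $Cx\ge(1-\varepsilon)\mathbf 1$. An algorithm must return an $\varepsilon$-solution or report that (1) is infeasible. Pure packing and pure covering LPs reduce to (1) by binary search on the objective. The problem also contains nonnegative linear systems and covering with box constraints.

Throughout, $\tilde O$ hides powers of $\log((m+n)/\varepsilon)$.

### Previous results

Width-independent solvers, whose cost does not depend on the magnitudes of the entries, go back to Luby and Nisan [LN93] for pure problems and to Young [Y01] for mixed ones. The best nearly linear bounds we know of are below, up to logarithmic factors.

| Source | Problem | Work | Depth |
|---|---|---|---|
| Young [Y14] | mixed | $N/\varepsilon^2$ | $1/\varepsilon^{4}$ |
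| Mahoney, Rao, Wang, Zhang [MRWZ16] | mixed | $N/\varepsilon^3$ | $1/\varepsilon^{3}$ |
| Chekuri, Quanrud [CQ18] | mixed | $N/\varepsilon+m/\varepsilon^2+n/\varepsilon^3$ | |
| Boob, Sawlani, Wang [BSW19] | mixed, $\le w$ nonzeros per row | $wN/\varepsilon$ | $w/\varepsilon$ |
| Koufogiannakis, Young [KY14] | pure | $N+(m+n)/\varepsilon^2$ | |
| Allen-Zhu, Orecchia [AO19]; Wang, Rao, Mahoney [WRM16] | pure | $N/\varepsilon$ | |
| Diakonikolas, Kornowski [DK26] | pure | $N/\varepsilon$ | $1/\varepsilon$ |
| **Theorem 1** | **mixed** | $N+\sqrt{N(m+n)}/\varepsilon$ | |
| **Theorem 2** | **mixed** | $N/\varepsilon$ | $1/\varepsilon$ |

The survey in [DK26], from November 2026, reports no width-independent algorithm for the mixed problem with depth better than $1/\varepsilon^2$. To our knowledge, two questions remained open:

- Does the bound of [KY14] extend to mixed programs? Koufogiannakis and Young asked for such an extension.
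- Can mixed programs be solved in nearly linear time at the accelerated rate $1/\varepsilon$, without the factor $w$ of [BSW19]?

### New results

We answer both questions affirmatively.

**Theorem 1.** There is a randomized algorithm with expected running time $\tilde O(N+\sqrt{N(m+n)}/\varepsilon)$ that returns an $\varepsilon$-solution or reports infeasibility. If (1) is feasible, it returns an $\varepsilon$-solution with probability at least $1-\varepsilon/(m+n)^2$.

**Theorem 2.** There is a deterministic algorithm that returns an $\varepsilon$-solution or correctly reports infeasibility, with work $O(NL^3/\varepsilon)$ and depth $O(L^4/\varepsilon)$, where $L=\Theta(\log((m+n)/\varepsilon))$.

Up to logarithms, Theorem 1 is at least as good as every work bound in the table. For example, take $m=n$, $N=n^{3/2}$ and $\varepsilon=n^{-1/2}$. The earlier bounds give $n^{5/2}$ for mixed programs and $n^2$ for pure ones, while Theorem 1 gives $n^{7/4}$ for both.

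Our main tool applies to matrices with arbitrary signs. Here $|G|$ is the entrywise absolute value.

**Theorem 3.** Let $G\in\mathbb R^{k\times l}$, $h\in\mathbb R^k$ and $\alpha\in(0,1/2]$. Let $\Lambda$ be an upper bound on $k+l$, on $1/\alpha$, and on all entries of $|G|$ and $|h|$. There is an algorithm with expected time $(\operatorname{nnz}G+(k+l)/\alpha^2)\operatorname{polylog}\Lambda$ and the following guarantee. If $G\xi^*\le h$ for some $\xi^*\ge0$ with $\|\xi^*\|_1\le\Lambda$, then with probability at least $1-1/\Lambda$ it returns $\xi\ge0$ with
$$G\xi\le h+\alpha\,(|G|\xi+|h|)+\Lambda^{-1}\mathbf 1 .$$

We count arithmetic operations on reals, including $\exp$, $\ln$, rounding and uniform random draws. Data structures use words of logarithmic length. We do not analyze bit complexity.

### Ideas and their sources

One tool we use is the parameterized subset sampling of Gan, Umboh, Wang, Wirth and Zhang [G+24]. They write each probability as a stored weight times a factor applied only at query time, so a cheap update can change all probabilities at once.

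A coupled multiplicative-weights process in the style of [GK95, KY14] must sample entries of a matrix whose rows and columns are both being rescaled. Our sampler for this task has a similar form. The rapidly changing scale is applied at query time. The other scale is a stored power of two that changes only logarithmically often, as in an approximate counter [M78]. This factorization gives Theorem 3. We use the data structure of [G+24] to implement it, although binary trees would also suffice up to a logarithm.

An outer iteration then reduces (1) to $\tilde O(1+\alpha/\varepsilon)$ calls to Theorem 3. Its ingredients have these precedents:

- The potential is derived from the area-convex regularizers of [S17, BSW19]. As in [JT23], we avoid solving their proximal problems.
- The look-ahead step is the extragradient idea [K76].
- Balancing long outer steps against a sampled inner solver follows [CJST19], which obtains the analogous bound for matrix games with additive error.

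Two devices remove the width. Overloaded packing rows are repaired at almost no cost in potential. Oversatisfied covering rows are scaled down, which has an effect similar to the logarithm of the covering constraints in [DK26].

## 2. Signed inequalities by subset sampling

We use the following result.

**Fact ([G+24, Theorem 1.1]).** A set of items with nonnegative one-word integer weights can be preprocessed in linear time and maintained under insertions and deletions in $O(1)$ time each. A query with nonnegative rational parameters $(a,b)$ returns each item independently with probability $\min\{1,\text{weight}/(a\cdot\text{total weight}+b)\}$. Its expected time is $O(1+\text{expected output size})$.

We also use Ville's inequality: a nonnegative supermartingale ever exceeds $\lambda$ times its initial value with probability at most $1/\lambda$.

**Lemma 4.** Let $K$ be a skew-symmetric $k\times k$ matrix, let $\alpha\in(0,1/2]$, and let $\Lambda$ bound $k$, $1/\alpha$ and the entries of $|K|$. In expected time $(\operatorname{nnz}K+k/\alpha^2)\operatorname{polylog}\Lambda$ one can compute a nonzero $Z\ge0$ such that, with probability at least $1-1/\Lambda$,
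$$KZ\le\alpha|K|Z+\Lambda^{-1}\|Z\|_1\mathbf 1 .$$

*Proof.* Round the entries toward zero to multiples of $1/(2\Lambda)$, multiply by $2\Lambda$, and replace $\Lambda$ by $2\Lambda^2$. This reduces the lemma to integer $K$. If some column is zero, return the corresponding unit vector.

Put $\beta=\alpha/32$ and $E=\lceil\log_2(2\Lambda^2+1)\rceil$. Choose an integer $J=O(\beta^{-2}\log\Lambda)$ with $e^{\beta^2J}\ge8\Lambda kEJ$.

*The process.* Each index $v$ has a *wealth* $W_v$, initially $1$, and a *level* $\ell_v$, initially $0$. Define
$$z_v=W_v2^{-\ell_v},\qquad S_{v'}=\sum_v|K_{vv'}|2^{-\ell_v},\qquad \Gamma=\sum_{v'}z_{v'}S_{v'} .$$
For each column $v'$, keep the structure of the Fact on the items $\{v:K_{vv'}\neq0\}$, with weights $|K_{vv'}|2^{E-\ell_v}$. Start from $Z=0$ and repeat the following round until some level reaches $E$.

1. Add $z/\Gamma$ to $Z$.
2. Draw $v'$ with probability $z_{v'}S_{v'}/\Gamma$, and query its structure with parameters $(1,0)$.
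3. Each returned $v$ receives a *hit* with the sign of $K_{vv'}$. Set $W_v\leftarrow\max\{1,(1\pm\beta)W_v\}$ according to that sign.
4. Whenever $v$ completes $J$ hits at its current level, increase $\ell_v$ by one and update its stored weights.

*Running time.* There are at most $kEJ$ hits. The probabilities in a query sum to $1$, so each round produces a hit with probability at least $1-1/e$. Hence there are $O(kEJ)$ rounds in expectation.

Keep the numbers $z_{v'}S_{v'}$ at the leaves of a binary tree of partial sums. A hit changes one leaf. A level change at $v$ changes $O(1)$ stored items and leaves for each nonzero in row $v$, and occurs at most $E$ times. To perform step 1 lazily, keep the running sum of $1/\Gamma$ and update $Z_v$ only when $z_v$ changes and at the end. The total expected time is $O((\operatorname{nnz}K+kJ)E\log\Lambda)$.

*Wealth stays bounded.* Write $K=K^+-K^-$ for the positive and negative parts. In a round, $v$ is hit at most once. The conditional probability of a hit of sign $\pm$ is
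$$2^{-\ell_v}(K^\pm z)_v/\Gamma .$$
Ignoring the floor at $1$, the expected change in $\sum_vW_v$ is therefore $\beta z^{\top}Kz/\Gamma=0$. The floor adds at most $1$ per hit. So
$$\sum_vW_v+kEJ-(\text{number of hits so far})$$
is a nonnegative supermartingale with initial value at most $2kEJ$. With probability at least $1-1/(2\Lambda)$, every wealth stays at most $e^{\beta^2J}$.

Let $X^\pm_{v\ell}$ count the hits of each sign that $v$ receives at level $\ell$. Wealth is at least $1$ when a level begins, and $\ln(1\pm\beta)\ge\pm\beta-\beta^2$. On the event above,
$$X^+_{v\ell}-X^-_{v\ell}\le2\beta J. \tag{2}$$

*Hits track $KZ$.* Let $Y^\pm_{v\ell}$ be the sum of the corresponding conditional probabilities over the rounds that begin with $\ell_v=\ell$. By step 1,
$$(K^\pm Z)_v=\sum_\ell2^\ell Y^\pm_{v\ell}.$$
For each of the $2kE$ pairs $(X,Y)$ and each $\theta=\pm\beta$, the process $\exp(\theta X-(e^\theta-1)Y)$ is a nonnegative supermartingale. With probability at least $1-1/(2\Lambda)$, all of them stay at most $e^{\beta^2J}$. Then
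$$(1-\beta/2)Y\le X+\beta J,\qquad X\le(1+\beta)Y+\beta J .$$
Since $X\le J$, these imply
$$|X^\pm_{v\ell}-Y^\pm_{v\ell}|\le3\beta J. \tag{3}$$

*Conclusion.* Let $\ell$ be the final level of $v$. Every earlier level contains exactly $J$ hits. By (2) and (3),
$$(KZ)_v\le16\beta J\,2^\ell,\qquad (|K|Z)_v\ge(1-6\beta)J(2^\ell-1)\ge \tfrac12J(2^\ell-1).$$
Thus $(KZ)_v\le\alpha(|K|Z)_v+J$. Applying the second inequality to an index that reached level $E$ gives $\Lambda\|Z\|_1\ge J\Lambda^2$. So $J\le\|Z\|_1/\Lambda$. ∎

**Proof of Theorem 3.** We homogenize the system and make it strictly feasible. Put $\vartheta=1/(2\Lambda)$, $\omega=1/(100\Lambda^2)$, and
$$F=\begin{pmatrix}G&-h\\ \mathbf 1^\top&-\Lambda\end{pmatrix},\qquad F'=F-\tfrac\alpha2|F|-\vartheta U,$$
where $U$ has ones in its last column and zeros elsewhere. Since $|F'|\le2|F|+\vartheta U$,
$$F'+\tfrac\alpha4|F'|\le F-\tfrac12\vartheta U,\qquad F'-\tfrac\alpha4|F'|\ge F-\alpha|F|-\tfrac98\vartheta U. \tag{4}$$

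Apply Lemma 4 to $K=\begin{pmatrix}0&-F'^\top\\F'&0\end{pmatrix}$ with parameters $\alpha/4$ and $1/\omega$. Normalize the output $(\hat\xi,\varphi)$ to have $\ell_1$-norm $1$, and write $\hat\xi=(\xi,\xi_0)$. On success,
$$(F'-\tfrac\alpha4|F'|)\hat\xi\le\omega\mathbf 1,\qquad -(F'+\tfrac\alpha4|F'|)^\top\varphi\le\omega\mathbf 1 .$$

Take the inner product of the second inequality with $(\xi^*,1)$. By (4), $\frac12\vartheta\|\varphi\|_1\le2\Lambda\omega$. Hence $\|\varphi\|_1\le0.1$ and $\|\xi\|_1+\xi_0\ge0.9$.

The first inequality and (4) give
$$F\hat\xi\le\alpha|F|\hat\xi+(\tfrac98\vartheta\xi_0+\omega)\mathbf 1 .$$
Its last row implies $\|\xi\|_1\le4\Lambda\xi_0+2\omega$, so $\xi_0\ge1/(10\Lambda)$. Its other rows show that $\xi/\xi_0$ satisfies the theorem, because $\frac98\vartheta+10\Lambda\omega\le1/\Lambda$. ∎

## 3. The outer iteration

### Normalization

A variable in no packing row can be set large enough to satisfy all its covering rows. Delete it and those rows. Scale each remaining column so that its largest packing entry is $10$.

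Adding $\varepsilon/(20n)$ to every coordinate of the output raises each packing row by at most $\varepsilon/2$. It also satisfies every covering row that has an entry of at least $20n/\varepsilon$. Delete those rows and halve $\varepsilon$.

Let $B$ be $P$ stacked on $C$. Put $\sigma_i=1$ for packing rows and $\sigma_i=-1$ for covering rows. Define
$$\rho=\frac{1000(m+n)^2}{\varepsilon},\qquad\delta=\rho^{-3},\qquad L=1+\ln\frac1\delta,\qquad\gamma=\frac1{10L}.$$
Every row sum of $B$ is at most $\rho$. When (1) is feasible, fix a solution $x^*$; it satisfies $x^*\le\mathbf 1$. Fix a step length $\eta\in[1/240,\rho]$.

### States and moves

A *state* is a pair $x\in[\delta,1]^n$, $y\in[1,\infty)^m$ with $Px\le10\cdot\mathbf 1$. Given a state, define
$$d=B^\top y,\qquad p_i=y_i\Big(1+\gamma\sum_jB_{ij}x_j(1-\ln x_j)\Big),\qquad \mu_i=\min\Big\{1,\frac{10}{B_ix}\Big\}.$$
Call row $i$ *heavy* if $\mu_i<1$. Only covering rows can be heavy.

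Let $A_i=\sigma_i\mu_iB_i$ and $b_i=\sigma_i\mu_i$, so that $Ax^*\le b$. Since $1\le 1-\ln x_j\le L$, we have $\mu_ip_i\le2y_i$. Therefore
$$|A|x\le10\cdot\mathbf 1,\qquad |A|^\top p\le2d. \tag{5}$$

Let $V$ be the disjoint union of the columns $j$ and the rows $i$. For $u\in\mathbb R^V$, put $w_j=x_j(1+u_j)$ and $q_i=p_i(1+u_i)$, and define
$$f_j(u)=-\eta\,\frac{(A^\top q)_j}{d_j},\qquad f_i(u)=\eta\,(Aw-b)_i .$$
Then $f(u)=f^0+\eta Mu$, where $f^0=f(0)$. The only nonzero entries of $M$ are $M_{ij}=A_{ij}x_j$ and $M_{ji}=-A_{ij}p_i/d_j$. By (5), $|f^0_v|\le10\eta$ for all $v$, and $Q=|M|/10$ has row sums at most $1$.

Give $V$ the weights $\pi_j=d_jx_j$ and $\pi_i=p_i$. Write $\langle g\rangle=\sum_v\pi_vg_v/\sum_v\pi_v$ for the weighted average of a vector. Products and functions of vectors are taken entrywise.

The identity $\pi_vM_{vv'}=-\pi_{v'}M_{v'v}$ has two consequences. First,
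$$\langle u\,(Mu)\rangle=0,\quad\text{and hence}\quad\langle uf(u)\rangle=\langle uf^0\rangle. \tag{6}$$
Second, $\sum_v\pi_vQ_{vv'}\le\pi_{v'}$. By Jensen's inequality, every convex $H\ge0$ with $H(0)=0$ then satisfies
$$\langle H(Q\nu)\rangle\le\langle H(\nu)\rangle\qquad\text{for all }\nu\ge0. \tag{7}$$

A *good move* is a pair $u\in[-1,\infty)^V$, $a\in[-1,1]^V$ such that

- **(G1)** $a\ge f(u)$;
- **(G2)** $B_iw\ge1$ for every heavy row $i$;
- **(G3)** $\langle a+3a^2-(1+u)f(u)\rangle\le\delta$.

These conditions can be checked in $O(N)$ time.

### The algorithm

Start from $x=\delta\mathbf 1$ and $y=\mathbf 1$. Perform $T=\lceil20L^2/(\eta\varepsilon)\rceil$ iterations of the following steps. Our parameters ensure $T\le\rho^2$.

1. **Move.** Obtain a good move $(u,a)$ and record its vector $w$.
2. **Update.** Put $y'_i=y_ie^{\gamma a_i}$ and $d'=B^\top y'$. Define $\tilde x$ by $d'_j\ln\tilde x_j=d_j(\ln x_j+a_j)$.
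3. **Repair.** For $\lambda\ge0$ indexed by the packing rows, let
$$x(\lambda)_j=\frac{\tilde x_j}{1+(P^\top\lambda)_j/d'_j}.$$
Start with $\lambda=\delta\mathbf 1$. While some row has $P_ix(\lambda)>9$, double $\lambda_i$ for all such rows simultaneously.
4. **Floor.** Set $x\leftarrow\max\{x(\lambda),\delta\}$ and $y\leftarrow\max\{y',1\}$. If some $y_i>\rho^5$, report infeasibility and stop.

Return the average $\bar w$ of the recorded vectors.

Step 4 produces a state. Indeed $Px\le(9+\delta\rho)\mathbf 1\le10\cdot\mathbf 1$, and the column scaling then forces $x\le\mathbf 1$.

The number $\ln y_i$ records the accumulated violation of row $i$. We bound it using the potential
$$\Phi(x,y)=\frac1\gamma\sum_iy_i+\sum_j(B^\top y)_j\,(x_j-x_j^*\ln x_j).$$
Statements about $\Phi$ assume that (1) is feasible. At a state all terms of $\Phi$ are nonnegative, so
$$\sum_iy_i\le\gamma\Phi,\qquad \sum_v\pi_v\le\sum_iy_i+1.1\sum_jd_jx_j\le2\Phi .$$

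**Lemma 5 (update).** We have $\tilde x\le4x$ and $\Phi(\tilde x,y')\le(1+2\delta)\Phi(x,y)$.

*Proof.* Put $\chi_i=e^{\gamma a_i}-1$. Then $|\chi_i|\le1.1\gamma|a_i|$ and $\chi_i\le\gamma a_i+\gamma^2a_i^2$. Write $d'_j=d_j(1+\theta_j)$, where $\theta_j=\sum_iB_{ij}y_i\chi_i/d_j$ is an average of the $\chi_i$. Then
$$\ln\frac{\tilde x_j}{x_j}=\frac{a_j-\theta_j\ln x_j}{1+\theta_j}\le\frac{1.11}{0.9}<\frac54 ,$$
so $\tilde x\le4x$. Using $e^r\le1+r+r^2$ for $r\le5/4$, we get
$$d'_j\tilde x_j-d_jx_j\le\pi_j\big[a_j+3a_j^2+\theta_j(1-\ln x_j)+3\theta_j^2\ln^2x_j\big].$$

By the definition of $p$,
$$\frac1\gamma\sum_iy_i\chi_i+\sum_j\pi_j\theta_j(1-\ln x_j)=\frac1\gamma\sum_ip_i\chi_i\le\sum_ip_i(a_i+\gamma a_i^2).$$
Jensen's inequality gives $\theta_j^2\le\sum_iB_{ij}y_i\chi_i^2/d_j$. Since $\ln^2x_j\le L(1-\ln x_j)$,
$$3\sum_j\pi_j\theta_j^2\ln^2x_j\le\frac{3L}\gamma\sum_ip_i\chi_i^2\le\sum_ip_ia_i^2 .$$
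So the terms of $\Phi$ that do not involve $x^*$ increase by at most $\sum_v\pi_v(a_v+3a_v^2)$.

By (G1) and $q\ge0$, the remaining terms change by
$$-\sum_jx_j^*d_ja_j\le\eta\, q^\top Ax^*\le\eta\, q^\top b=-\sum_v\pi_v(1+u_v)f_v(u).$$
By (G3), the total change is at most $\delta\sum_v\pi_v\le2\delta\Phi(x,y)$. ∎

**Lemma 6 (repair).** Step 3 ends after $O(L)$ rounds, and then $\Phi(x(\lambda),y')\le\Phi(\tilde x,y')+\delta m$.

*Proof.* The vector $x(\lambda)$ only decreases, so a row doubled in some round was doubled in every earlier round. Such a row satisfies
$$9\lambda_i<\lambda^\top Px(\lambda)\le\sum_jd'_j\tilde x_j\le\rho^{O(1)} .$$
This bounds the number of rounds.

Consider a round that changes $\lambda$ to $\lambda+\Delta\le2\lambda$. The denominators in $x(\lambda)$ at most double. Together with Cauchy–Schwarz, this gives
$$\sum_jd'_j\big(x(\lambda)_j-x(\lambda+\Delta)_j\big)\ge\frac12\sum_i\Delta_i\sum_jP_{ij}\frac{x(\lambda)_j^2}{\tilde x_j}\ge\frac12\sum_i\Delta_i\frac{(P_ix(\lambda))^2}{P_i\tilde x}\ge\sum_i\Delta_i .$$
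The last step uses $P_i\tilde x\le40$, and $P_ix(\lambda)>9$ whenever $\Delta_i>0$.

Thus replacing $\tilde x$ by the final $x(\lambda)$ lowers $\sum_jd'_jx_j$ by at least $\|\lambda\|_1-\delta m$. It raises the terms involving $x^*$ by
$$\sum_jd'_jx_j^*\ln\big(1+(P^\top\lambda)_j/d'_j\big)\le\lambda^\top Px^*\le\|\lambda\|_1 .\qquad∎$$

**Proposition 7.** Suppose every move is good. If the algorithm returns $\bar w$, then $\bar w$ is an $\varepsilon$-solution. If (1) is feasible, the algorithm does not report infeasibility.

*Proof.* Each recorded $w$ is nonnegative. In each iteration, $a_i\ge\eta\sigma_i(B_iw-1)$ for every row. For a row that is not heavy, this is (G1). For a heavy row, (G1) and (G2) give $a_i\ge\eta\mu_i(1-B_iw)\ge\eta(1-B_iw)$. Summing over the iterations,
$$\gamma\eta T\,\sigma_i(B_i\bar w-1)\le\ln y_i\le5\ln\rho\le2L .$$
By the choice of $T$, $\sigma_i(B_i\bar w-1)\le\varepsilon$.

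Now suppose (1) is feasible, and let $\Phi$ be the potential at the start of an iteration. Flooring $x$ adds at most $\delta\rho\sum_iy'_i\le\rho^{-2}\Phi/2$. Flooring $y$ raises each $y'_i$ by at most $\gamma$, so it adds at most $m(1+\gamma\rho L)$. With Lemmas 5 and 6, the next state has potential at most
$$(1+\rho^{-2})\Phi+\rho^2 .$$
So $\Phi+\rho^4$ grows by a factor of at most $1+\rho^{-2}$ per iteration. Initially $\Phi\le\rho^4$, and $T\le\rho^2$. Hence $y_i\le\Phi\le2e\rho^4<\rho^5$ throughout. ∎

## 4. Short moves: proof of Theorem 2

Take $\eta=1/240$, $u=12f^0$ and $a=f(u)$. Then $|u_v|\le1/2$ and $|a_v|\le15\eta\le1$, and (G1) holds. Since $w\ge x/2$, every heavy row has $B_iw\ge5$, so (G2) holds.

Write $\|g\|=\langle g^2\rangle^{1/2}$. Applying (7) to the square function gives
$$\|f(u)-f^0\|\le10\eta\|u\|=\tfrac12\|f^0\| .$$
By (6), the left side of (G3) equals
$$3\|f(u)\|^2-12\|f^0\|^2\le\big(\tfrac{27}4-12\big)\|f^0\|^2\le0 .$$
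So the move is good, and Proposition 7 applies.

There are $O(L^2/\varepsilon)$ iterations. Each uses $O(L)$ matrix–vector products and entrywise operations, each with work $O(N)$ and depth $O(L)$. ∎

## 5. Long moves: proof of Theorem 1

**Lemma 8.** Let $1\le\eta\le\rho$, and consider a state with all $y_i\le\rho^5$. In expected time $\tilde O(N+(m+n)\eta^2)$ one can compute a pair $(u,a)$ that, if (1) is feasible, is a good move with probability at least $1-\rho^{-3}$.

The idea is to write a linear system in the displacement $u$. The errors allowed by Theorem 3 then enter (G3) only at second order, where they can be absorbed.

*Proof.* Put $\kappa=1/20000$. Let $c>0$ be a sufficiently small absolute constant, and set
$$\alpha=c/\eta,\qquad\zeta=c\delta,\qquad\tau=\kappa/\eta .$$
In the error estimates below, the constants in $O(\cdot)$ do not depend on $c$.

Let $\mathcal D=\{1,\frac12,\frac14,\dots\}$, ending at the first element that is at most $\zeta$. For $z\ge0$, define the convex function
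$$H(z)=\max_{0\le s\le1}(2sz-s^2)=\begin{cases}z^2,&z\le1,\\2z-1,&z\ge1.\end{cases}$$

**Step 1: the system.** The variables are $u^+,u^-,t,r\in\mathbb R^V_{\ge0}$. Abbreviate $\bar u=u^+-u^-$ and $\nu=u^++u^-$. Impose (a)–(d) for every $v\in V$, together with (e):

- (a) $u_v^-\le1$;
- (b) $f_v(\bar u)\le2\kappa$;
- (c) $sf_v(\bar u)-\kappa s^2\le t_v$ for all $s\in\pm\mathcal D$;
- (d) $2s\nu_v-s^2\le r_v$ for all $s\in\mathcal D$;
- (e) $\langle t+\kappa r-\bar uf^0\rangle\le0$.

This linear system has $O(NL)$ nonzeros, $O((m+n)L)$ rows and columns, and coefficients of size $O(\eta)$.

**Step 2: it has a solution of size $\rho^{O(1)}$.** Let
$$R=\frac{2\sum_v\pi_v}{\delta\min_v\pi_v}=\rho^{O(1)} .$$
By Kakutani's fixed point theorem, there is $u\in[-1,R]^V$ such that each $u_v$ maximizes the concave function $s\mapsto sf_v(u)-\kappa H(|s|)$ on $[-1,R]$.

Let $u^*\in[-1,1/\delta]^V$ be the vector that corresponds to $w=x^*$ and $q=0$. For columns, $f_j(u^*)=0$. For rows, $f_i(u^*)\le0$ and $u_i\ge-1=u_i^*$. Maximality and (6) give
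$$\kappa\langle H(|u|)-H(|u^*|)\rangle\le\langle(u-u^*)f(u)\rangle=\langle(u-u^*)f(u^*)\rangle\le0 .$$
Hence $\langle H(|u|)\rangle\le2/\delta$. So $H(|u_v|)\le R<H(R)$, and $u_v<R$ for all $v$. The first-order condition at $u_v$ now gives $f_v(u)\le2\kappa$.

Take $u^\pm$ to be the positive and negative parts of $u$. Take $r=H(|u|)$ and $t=uf(u)-\kappa r$. Maximality gives $t\ge0$ and (c). The definition of $H$ gives (d), and (6) gives (e).

**Step 3: the move.** Apply Theorem 3 with accuracy $\alpha$ and a sufficiently large $\Lambda=\rho^{O(1)}$ with $\Lambda\ge1/\zeta$. Assume that it succeeds. From now on, $u^\pm,t,r$ denote its output.

Write $\bar f=f(\bar u)$ and $e=\eta|M|\nu=10\eta Q\nu$. Since $\zeta\le\alpha$, the guarantees of Theorem 3 give:

- (a′) $u^-_v\le1+4\alpha$;
- (b′) $\bar f_v\le2\kappa+\alpha(e_v+12\eta)$;
- (c′) $s\bar f_v\le(1+\alpha)(t_v+\kappa s^2)+\alpha|s|(e_v+|f_v^0|)+\zeta$ for $s\in\pm\mathcal D$;
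- (d′) $2(1-\alpha)s\nu_v\le(1+\alpha)(r_v+s^2)+\zeta$ for $s\in\mathcal D$;
- (e′) $(1-\alpha)\langle t+\kappa r\rangle\le\langle\bar uf^0\rangle+\alpha\langle\nu|f^0|\rangle+\zeta$.

Define $\hat u_i=\bar u_i+\alpha\sigma_iu_i^+$ on rows and $\hat u_j=\bar u_j$ on columns. The move is
$$u=(1-\tau)\hat u,\qquad a=\max\{f(u),-1/6\}.$$
For small $c$ we have $\tau\ge4\alpha$. Hence $u\ge-\mathbf 1$ by (a′), and $|u|\le\nu$. Since $f$ is affine,
$$f(u)=(1-\tau)f(\hat u)+\tau f^0. \tag{8}$$

**Step 4: conditions (G1) and (G2).** By (a′), $\eta|M|u^-\le20\eta\mathbf 1$.

For a column $j$, we have $M_{ji}=-\sigma_i|M_{ji}|$. So (b′) gives
$$f_j(\hat u)=\bar f_j-\alpha\eta(|M|u^+)_j\le2\kappa+32c .$$
For a row $i$, we have $f_i(\hat u)=\bar f_i=f_i^0+\sigma_i\eta(|M|u^+-|M|u^-)_i$. Thus $e_i\le|\bar f_i|+50\eta$, and (b′) gives
$$\bar f_i\le2\kappa+\alpha|\bar f_i|+62c .$$
For small $c$, both cases yield $f_v(\hat u)\le3\kappa$.

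By (8), $f_v(u)\le13\kappa<1/6$. So $|a_v|\le1/6$, and (G1) holds.

A heavy row has $f_i^0=\eta(\mu_i-10)\le-9\eta$. By (8), $f_i(u)\le3\kappa-9\kappa<0$, which means $B_iw>1$. So (G2) holds.

**Step 5: condition (G3).** For each $v$, choose $s_v\in\pm\mathcal D$ with the sign of $a_v$ and the least magnitude that is at least $6|a_v|$. If $a_v=0$, either sign will do. Then $s_v^2\le144a_v^2+\zeta^2$. Checking the two cases in the definition of $a$ gives
$$a+3a^2-f(u)=6af(u)-3a^2\le sf(u)-s^2/48+\zeta .$$
Put $S=\langle s^2\rangle$ and $D=\langle H(\nu)\rangle$. By (6), the left side of (G3) is at most
$$\langle sf(u)-uf^0\rangle-S/48+\zeta. \tag{9}$$

*Bounding the error terms.* Let $g=\min\{Q\nu,1\}$. We claim that
$$|f^0|\le10\eta(|s|+g).$$
If $|s_v|=1$ or $g_v=1$, this follows from $|f^0_v|\le10\eta$. Otherwise $f_v(u)=a_v$, so $|f_v^0|\le|a_v|+\eta(|M|\nu)_v\le|s_v|+10\eta g_v$.

By (7), $\langle g^2\rangle\le\langle H(Q\nu)\rangle\le D$. Cauchy–Schwarz then gives
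$$\langle|s||f^0|\rangle\le10\eta\big(S+\sqrt{SD}\big). \tag{10}$$
Using also $2s'z\le s'^2+H(z)$ for $0\le s'\le1$, we get
$$\langle|s|e\rangle,\quad\langle|s||f^0|\rangle,\quad\langle\nu|f^0|\rangle\ \le\ 15\eta(S+D). \tag{11}$$

*Bounding $r$ from below.* If $\nu_v\ge\min\mathcal D$, let $s'$ be the largest element of $\mathcal D$ that is at most $\nu_v$. Then $s'^2\le s'\nu_v$ and $s'\nu_v\ge H(\nu_v)/2$. So (d′) gives $r_v\ge H(\nu_v)/3-\zeta$. If $\nu_v<\min\mathcal D$, the same inequality holds because $r_v\ge0$. Hence
$$\langle r\rangle\ge D/3-\zeta .$$

*Combining the inequalities.* Multiply (e′) by $(1+\alpha)/(1-\alpha)$. Using $|\bar u|\le\nu$, (11) and $\alpha\eta=c$, we obtain
$$(1+\alpha)\langle t\rangle+\kappa D/3\le\langle\bar uf^0\rangle+O(c)(S+D)+O(\zeta).$$
Averaging (c′) at the chosen values $s_v$ and using (11) gives
$$\langle s\bar f\rangle\le(1+\alpha)\langle t\rangle+\kappa S+O(c)(S+D)+\zeta .$$
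We also have $|\hat u-\bar u|\le\alpha\nu$ and $|f(\hat u)-\bar f|\le\alpha e$. By (11), replacing $\bar u$ by $\hat u$ costs another $O(c)(S+D)$. For small enough $c$, therefore,
$$\langle sf(\hat u)-\hat uf^0\rangle\le2\kappa S-\kappa D/4+O(\zeta).$$

Now use (8), (10) and $10\sqrt{SD}\le200S+D/8$:
$$\begin{aligned}\langle sf(u)-uf^0\rangle&=(1-\tau)\langle sf(\hat u)-\hat uf^0\rangle+\tau\langle sf^0\rangle\\&\le2\kappa S-\kappa D/8+10\kappa\big(S+\sqrt{SD}\big)+O(\zeta)\\&\le212\kappa S+O(\zeta).\end{aligned}$$
Since $212\kappa<1/48$, the quantity (9) is at most $O(\zeta)=O(c\delta)$. This is at most $\delta$ for small $c$, so (G3) holds.

The running time is that of Theorem 3 on the system of Step 1, which is $\tilde O(N+(m+n)\eta^2)$. ∎

**Proof of Theorem 1.** Run the algorithm of Section 3 with
$$\eta=\max\Big\{1,\sqrt{N/(m+n)}\Big\},$$
obtaining moves from Lemma 8. Check each move, and report infeasibility if a call fails to produce a good one.

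By Proposition 7, any returned vector is an $\varepsilon$-solution. If (1) is feasible, all $T\le\rho^2$ moves are good with probability at least $1-1/\rho$, and then a vector is returned.

Since $m+n\le2N$, each iteration takes expected time $\tilde O(N)$. There are $T=O(1+L^2/(\eta\varepsilon))$ iterations. The total expected time is
$$\tilde O\Big(N+\frac N{\eta\varepsilon}\Big)=\tilde O\Big(N+\frac{\sqrt{N(m+n)}}{\varepsilon}\Big).\qquad∎$$
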